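\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Lc}{\mathcal L}
\newcommand{\C}{\mathcal C}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\vr}{\varrho}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{problem}{Main Problem}
\newtheorem*{prob}{Reduced Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

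\begin{document}
\title[Unsteady flows past a moving profile]{Unsteady flows past a moving profile
which sheds a vortex line from the trailing edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the two dimensional incompressible Euler equations outside
a moving airfoil which sheds a free vortex line from its cusped trailing edge under
the Kutta condition. The airfoil may be thick and cambered. Its motion is analytic in
time and starts compatibly from a Kutta flow. The solution exists for a short time for
motions of any size, and on any given time interval for small manoeuvres. It is unique
in a class of convergent power series, and its first order term solves Wagner's
equation. The main obstacles are the Kelvin--Helmholtz instability and the Abel type
equation for the shed circulation. We find spaces in which neither causes a loss of
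derivatives, and then locate the vortex line by the implicit function theorem.
\end{abstract}
\maketitle

\section{Introduction}

When an airfoil changes its incidence, its circulation changes, and the opposite
circulation must be left in the fluid. In Prandtl's description \cite{P}, a vortex line
(vortex sheet) leaves the trailing edge at exactly the rate which keeps the velocity
bounded there. This is the unsteady Kutta condition; see the survey \cite{Cr}. Wagner
\cite{W}, Theodorsen \cite{Th}, and von K\'arm\'an and Sears \cite{KS} solved the linear
problem in which the line is frozen on the undisturbed streamline. The nonlinear problem,
in which the line moves with the flow, has been computed extensively
\cite{J,JS,LA,XM}. However, we know of no published proof that it has a solution.
The aim of this paper is to give one.

The existing rigorous results treat parts of this picture. Chen, Xin and Zang
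\cite{CXZ} constructed \emph{steady} subsonic flows with a vortex line attached to the
cusp of a thin profile; see \cite{CYZ} for the corresponding problem in a nozzle.
For unsteady vortex lines away from boundaries, analytic solutions were obtained by Sulem,
Sulem, Bardos and Frisch \cite{SSBF} and by Duchon and Robert \cite{DR}. That problem is
ill-posed in Sobolev spaces \cite{CO}, and sufficiently regular nondegenerate
solutions are necessarily analytic \cite{Le,Wu}. Weak solutions outside obstacles with
corners are constructed in \cite{GL}, but they create no vorticity at the corners and
do not satisfy a Kutta condition. The analysis of the unsteady Kutta condition in
\cite{LW} concerns a linearized flow with a flat wake.

We consider an analytic profile with a cusp, with no restriction on its thickness or camber,
in a prescribed analytic motion of translation and rotation. We find the vortex line and
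its strength, prove that the line leaves the cusp tangentially, and prove that the velocity
is H\"older continuous on each side of it up to the edge. We also justify the classical linear
equation for the shed circulation on every finite time interval.

There are three difficulties. The first is the Kelvin--Helmholtz instability. The usual
remedy is a Cauchy--Kovalevskaya theorem, but here there is no initial curve, and new
points of the line are created at a singular point of the boundary. The second is that
the Kutta condition is an Abel type equation whose kernel depends on the unknown line.
Its inversion costs half a derivative in time, and no further integration in time is
available to absorb a loss. The third is that the line is in general singular at
both of its ends.

Our strategy is the one introduced in \cite{CXZ} for the steady problem. We fix the
domain by Lagrangian type coordinates, solve the problem for a \emph{given} line together
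with the regularity condition at the cusp, and determine the line by the implicit function
theorem at the unperturbed state. The weighted H\"older spaces of \cite{CXZ} cannot be
used, because of the instability. Instead, we expand in powers of a variable
$\vr$, comparable to $\sqrt t$, at fixed relative position $s$ along the line.
For each power, the transport equation is an ordinary differential equation in $s$ which
starts at the edge, and it gains one derivative in both variables. The use of
$\ell^1$ algebras to construct vortex lines by a fixed point argument goes back to \cite{DR}.
The Kutta condition plays a second role: it cancels the one term in the time derivative of
the Cauchy integral which would lose regularity. Long time intervals are reached by
choosing $\vr$ through a conformal map.

In \S2 we formulate the problem and state the results. In \S3 we transform it to a fixed
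square. In \S4 we find the circulation and the velocity for a given line. In \S5 we
construct the line and complete the proofs.

\section{Statement of the problem and the main results}

Outside a moving rigid profile $\mathcal B$, and with the fluid at rest at infinity, consider
\begin{equation}\label{euler}
u_t+\div(u\otimes u)+\nabla p=0,\qquad \div u=0 .
\end{equation}
Let $z\in\mathbb C$ be a coordinate attached to $\mathcal B$, with origin at the trailing
edge. In these axes the point $z$ of the profile has velocity $\ell(t)+i\Omega(t)z$, and
$v=u-\ell-i\Omega z$ is the relative velocity of the fluid.

{\bf The profile.} Let $F$ map $\mathbb H=\{\Re\zeta>0\}$ conformally onto the complement
of $\mathcal B$ in the Riemann sphere, with $F(1)=\infty$. We assume that $F$ extends
holomorphically across $i\mathbb R\cup\{\infty\}$ and that
\[
F(\zeta)=\zeta^2+O(\zeta^3).
\]
Thus the trailing edge is a cusp; the leading coefficient is normalized by the choice of axes
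and of the unit of length. All Joukowski profiles are included. So is the plate
$[-1,0]$, for which $F=\zeta^2/(1-\zeta^2)$.

Fix the initial circulation $\Gamma_0$. Without a vortex line, the relative flow has the
stream function
\[
\psi=\psi^{\rm h}-\Im(\bar\ell F)+\tfrac12\Omega|F|^2 .
\]
Here $\psi^{\rm h}-\frac{\Gamma_0}{2\pi}\log|\zeta-1|$ is harmonic in $\mathbb H$, and
$\psi=0$ on $i\mathbb R\cup\{\infty\}$. The function $\psi$ is real analytic up to the
boundary, and $\Delta\psi=O(|\zeta|^2)$. Hence
$\psi=-f\Re\zeta+U\Im\zeta^2+O(|\zeta|^3)$, and
\begin{equation}\label{V}
V(t,\zeta):=-2i\partial_{\bar\zeta}\psi=if(t)+2U(t)\bar\zeta+O(|\zeta|^2),
\end{equation}
where $f$ and $U$ are real linear functions of $(\ell,\Omega,\Gamma_0)$. We assume that
\begin{equation}\label{H}
f(0)=0,\qquad U(0)=1,\qquad f'(0)=0 .
\end{equation}
The first two conditions say that the initial flow is a Kutta flow which leaves the edge, and
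they fix the unit of time. The third holds, for example, if $\ell'(0)=\Omega'(0)=0$.

{\bf Conditions on the vortex line.} Let $\Gamma(\sigma)$ be the circulation shed up to time
$\sigma$. Let $F(Z(t,\sigma))$ be the position at time $t$ of the point shed at time
$\sigma$. By the method of images,
\begin{equation}\label{v}
v=\frac{V+V_\Gamma}{\overline{F'}},\qquad
\overline{V_\Gamma(t,\zeta)}=\frac1{2\pi i}\int_0^t
\Big(\frac1{\zeta-Z(t,\sigma)}-\frac1{\zeta+\overline{Z(t,\sigma)}}\Big)d\Gamma(\sigma).
\end{equation}
This field satisfies the slip condition, and the circulation of $u$ at infinity remains
$\Gamma_0$. On the line itself, $V_\Gamma$ denotes the principal value. The line moves with
the mean velocity, and the Kutta condition requires $V+V_\Gamma$ to vanish at $\zeta=0$:
\begin{gather}
Z_t=\frac{(V+V_\Gamma)(t,Z)}{|F'(Z)|^2}\quad(t>\sigma),\qquad Z(\sigma,\sigma)=0,\label{BR}\\
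\frac1\pi\int_0^t\Re\frac1{Z(t,\sigma)}\,d\Gamma(\sigma)=f(t).\label{kutta}
\end{gather}

\begin{definition}\label{def}
A pair $(Z,\Gamma)$ is a {\bf shedding solution} on $[0,T]$ if:
\begin{enumerate}
\item $Z$ is continuous, $\Gamma\in C^1([0,T])$, $\Gamma(0)=0$, and \eqref{BR}, \eqref{kutta} hold;
\item for $t>0$, $\Sigma_t=F(Z(t,[0,t]))$ is a simple $C^{1,1/6}$ arc which leaves the edge in
the direction of the positive real axis and otherwise lies in the fluid;
\item $v$ is bounded near $\Sigma_t$ and H\"older continuous on each side of it, up to the edge;
\item $u$ solves \eqref{euler} in the sense of distributions, for some pressure $p$.
\end{enumerate}
\end{definition}

\begin{problem}
Given a profile and a motion which satisfy \eqref{H}, find a shedding solution.
\end{problem}

We now introduce the spaces. For a Banach space $X$, let $\ell^1(X)$ be the space of series
$\chi=\sum_{n\ge0}\vr^n\chi_n$ with $\sum\|\chi_n\|_X<\infty$. We write $D=\vr\partial_\vr$.
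For scalar series, $\chi^*$ is obtained by conjugating the coefficients, and $\chi$ is
\emph{real} if $\chi^*=\chi$. Let $\Ss^a$ be the space of scalar series with
$\sum(1+n)^a|\chi_n|<\infty$. For functions of $s\in(0,1)$ or $s\in(-1,1)$, put
\[
\|\chi\|_n=\|\chi_s\|_{L^{3/2}}+(1+n)\|s\chi\|_{L^{3/2}},
\]
and define, with the natural norms,
\[
\A=\Big\{\chi:\sum_n\|\chi_n\|_n<\infty\Big\},\qquad
\K=\{k\in\A: sk_s\in\A\}.
\]
Let $\K_r$ consist of those $k\in\K$, defined for $s\in(0,1)$, for which $k(\vr,0)$ is real.

A \emph{clock} on $[0,T]$ is a real series $h$, holomorphic near $|\vr|\le1$, with $h(0)=0$,
$h(1)=\sqrt T$ and $h'>0$ on $[0,1]$. We look for solutions of the form
\begin{equation}\label{ansatz}
\begin{gathered}
t=h(\vr)^2,\qquad \sigma=h\big(\vr\sqrt{1-s^2}\big)^2,\qquad 0\le\vr,s\le1,\\
Z(t,\sigma)=\vr s\,k(\vr,s),\qquad \Gamma(t)=\int_0^\vr2\vr'\gamma(\vr')\,d\vr',
\end{gathered}
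\end{equation}
where
\begin{equation}\label{class}
k\in\K_r,\qquad k(0,\cdot)=h'(0),\qquad \gamma\in\Ss^{1/6}\text{ is real}.
\end{equation}

\begin{main}
Let $\mathcal B$ be any profile as above.
\begin{itemize}
\item[(a)] Let $(\ell,\Omega)$ be real analytic near $t=0$ and satisfy \eqref{H}. Then there is
a shedding solution on $[0,T]$ for some $T>0$.
\item[(b)] Let $(\ell_0,0,\Gamma_0)$ be a steady flight with $f=0$ and $U=1$, and let $T>0$ be
arbitrary. Let $(\ell_1,\Omega_1)$ be real analytic on $[0,T]$ and vanish at $t=0$. Denote by
$f_1$ the function $f$ belonging to $(\ell_1,\Omega_1,0)$, and assume $f_1'(0)=0$. Then there
is $\ve_0>0$ such that, for $|\ve|\le\ve_0$, the motion $(\ell_0+\ve\ell_1,\ve\Omega_1)$ has a
shedding solution on $[0,T]$.
\end{itemize}
In both cases the solution has the form \eqref{ansatz}--\eqref{class} for a suitable clock, which is
$h=\sqrt T\vr$ in case {\rm(a)}, and $\Gamma'(t)=O(t^{3/2})$. For that clock it is the only
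solution of this form.
\end{main}

\begin{remark}
We comment on the hypotheses and the scope of the theorem.
\begin{enumerate}
\item By \eqref{kutta}, circulation is actually shed unless $f\equiv0$.
\item In view of \cite{CO,Le,Wu}, it is natural to assume analyticity. We do not prove that the
motion must be analytic, and we do not claim uniqueness outside the stated class. The
uniqueness requires no smallness.
\item The condition $f'(0)=0$ makes the induced velocity Lipschitz at the free end of the line.
Impulsive starts and edges with a nonzero angle are not covered.
\item The number $\ve_0$ depends on $T$. We make no claim about the eventual roll-up of the line.
\end{enumerate}
\end{remark}

In case (b), let $F(Z^0(\xi))$ be the position, in the steady flow, of the particle which left
the edge a time $\xi^2$ earlier.

\begin{theorem}[Validity of the linear theory]\label{thm-lin}
In case {\rm(b)}, the pair $(k,\gamma)\in\K\times\Ss^{1/6}$ depends analytically on $\ve$, and
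\[
|Z(t,\sigma)-Z^0(\sqrt{t-\sigma})|\le C|\ve|\sqrt{t-\sigma},\qquad
\|\Gamma-\ve\Gamma_1\|_{C^1([0,T])}\le C\ve^2,
\]
where $\Gamma_1(0)=0$ and
\begin{equation}\label{wagner}
\frac1\pi\int_0^t\Re\frac1{Z^0(\sqrt{t-\sigma})}\,\Gamma_1'(\sigma)\,d\sigma=f_1(t).
\end{equation}
\end{theorem}

\begin{remark}
For the plate with $\ell_0=-1$, one has $Z^0=\xi/\sqrt{1+\xi^2}$ and
$f_1=\frac14\Omega_1-\Im\ell_1$. Then \eqref{wagner} is Wagner's equation \cite{W,KS}, with the
kernel $\sqrt{(1+t-\sigma)/(t-\sigma)}$ and the downwash at three quarters of the chord.
\end{remark}

\section{Reformulation of the Main Problem}

In the coordinates \eqref{ansatz}, the edge is $s=0$ and the free end is $s=1$. At fixed
$\sigma$, the operator $\vr\,d/d\vr$ equals $D+s^{-1}(1-s^2)\partial_s$. Extend $k$ by
$k(\vr,-s)=k^*(\vr,s)$, and set
\[
w=sk,\qquad \phi=\frac{\gamma(\vr\sqrt{1-s^2})}{k},\qquad
\C_w\chi(s)={\rm p.v.}\!\int_{-1}^1\frac{\chi(s')\,ds'}{w(s)-w(s')}.
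\]
For real $\vr$, the curve $\vr w$ is the vortex line together with its mirror image. If
$k\in\K_r$, then $sk_s$ vanishes at $s=0$, because it is continuous and $k_s\in L^{3/2}$.
Hence $k$ and $w_s=k+sk_s$ belong to $\A$ on $(-1,1)$. Below, $\int$ without limits means
$\int_{-1}^1ds$.

Formula \eqref{v} becomes
\begin{equation}\label{split}
\overline{V_\Gamma(t,\vr\eta)}=\frac{\vr}{\pi i}\int\frac{w\phi}{\eta-w}
=-\frac{\vr}{\pi i}\int\phi+\frac{\vr\eta}{\pi i}\int\frac{\phi}{\eta-w},
\end{equation}
and the Kutta condition \eqref{kutta} becomes
\begin{equation}\label{K}
\M_k\gamma:=\frac1\pi\int\phi=\frac{f(t)}{\vr}.
\end{equation}
When \eqref{K} holds, the first term on the right of \eqref{split} equals $if$. Thus the last
term is $\overline{V_\Gamma+if}$.

Put $m=|2\zeta/F'(\zeta)|^2$, so that $m(0)=1$. Then \eqref{BR} reads
$(Z^2)_t=m(V+V_\Gamma)/(2\bar Z)$. We regard real analytic functions of $\zeta$ as holomorphic
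functions of $(\zeta,\bar\zeta)$. By \eqref{V}, the function $\frac12m(V-if)-U\bar\zeta$ vanishes to
second order at $\zeta=0$. Hence, at $(\zeta,\bar\zeta)=(\lambda k,\lambda k^*)$,
\[
\frac{m(V-if)}{2\bar\zeta}=U(t)+\lambda\,G(t,\lambda,k,k^*),
\]
where $G$ is holomorphic, also at $\lambda=0$, as long as $k^*\ne0$. Set
$\theta=2hh'/\vr$. Under \eqref{K}, equation \eqref{BR} is equivalent to
\begin{equation}\label{T}
\Big(D+2+\frac{1-s^2}{s}\partial_s\Big)(s^2k^2)=\N\qquad(0<s<1),
\end{equation}
where
\begin{equation}\label{N}
\N=\theta\Big\{U(t)+\vr s\,G(t,\vr s,k,k^*)+m\Big(\frac{\C_w\phi}{2\pi i}\Big)^*\Big\}.
\end{equation}

\begin{prob}
Find $(k,\gamma)$ in the class \eqref{class} which solves \eqref{K} and \eqref{T}.
\end{prob}

{\bf The small parameter.} In case (a), we replace $(t,\zeta,\Gamma)$ by
$(\ve^2t,\ve\zeta,\ve^2\Gamma)$ and work on $[0,1]$. The equations keep their form, with the data
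\[
m_\ve=m(\ve\zeta),\quad V_\ve=\ve^{-1}V(\ve^2t,\ve\zeta),\quad
f_\ve=\ve^{-1}f(\ve^2t),\quad U_\ve=U(\ve^2t).
\]
At $\ve=0$ these are $m=1$ and $V=2\bar\zeta$, and we put $Z^0(\xi)=\xi$. In both cases, therefore,
the data are analytic in $\ve$, they are steady for $\ve=0$, and
\begin{equation}\label{fam}
f_\ve\big|_{\ve=0}\equiv0,\qquad f_\ve=O(t^2),\qquad U_\ve(0)=1 .
\end{equation}

In case (b), the steady flow is a conformal image of the flow past a circle with two stagnation
points on the circle. The streamline leaving the edge is a simple curve which runs to infinity
and contains no other stagnation point. Near $0$ we have
$\psi=\Re\zeta\,(2\Im\zeta+O(|\zeta|^2))$, so this streamline is an analytic graph over
$a=\Re\zeta$, tangent to the real axis. Along it, $2a\dot a$ is an analytic function of $a$ which
equals $1$ at $a=0$. Hence the time of flight is $a^2(1+O(a))$, with an analytic factor.
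It follows that $Z^0$ is analytic and injective on $[0,\sqrt T]$, with nonvanishing derivative,
and that
\begin{equation}\label{Z0}
Z^0(\xi)=\xi+O(\xi^2),\qquad \Re Z^0(\xi)>0\quad(\xi>0).
\end{equation}

The pair $k^0=Z^0(\sqrt{t-\sigma})/(\vr s)$, $\gamma=0$ solves \eqref{K} and \eqref{T} for
$\ve=0$. We choose the clock so that it is nondegenerate on a complex disc.

\begin{lemma}\label{base}
There are a clock $h$ and $R>1$ such that $k^0$ is holomorphic near $|\vr|\le R$, with values in
$W^{2,3/2}(0,1)$. Moreover, $k^0(0,\cdot)=h'(0)$, $k^0(\vr,0)$ is real, and for $|\vr|\le R$:
\begin{enumerate}
\item $|w^0(\vr,s)-w^0(\vr,s')|\ge c|s-s'|$ for $s,s'\in[-1,1]$, where $w^0=sk^0$ and $c>0$;
\item for $0\le s\le1$, the point $(t,\vr sk^0,\vr sk^{0*})$ stays in a compact set near which the
data are holomorphic for small $\ve$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), take $h=\vr$, so that $k^0=1$. In case (b), for small $\delta>0$, take
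\[
h=\delta\log\frac1{1-\kappa\vr},\qquad \kappa=1-e^{-\sqrt T/\delta},\qquad
1-\kappa R=\tfrac12(1-\kappa).
\]
For $|\vr|\le R$, the value $h(\vr)$ lies within $O(\delta)$ of $[0,\sqrt T]$. For $0\le\nu\le1$,
the argument of $h'(\nu\vr)$ lies between $0$ and $\beta=\arg h'(\vr)$, and $|\beta|<\pi/2$.
For $0\le y,y'\le1$,
\begin{equation}\label{fact}
h(y'\vr)^2-h(y\vr)^2=\vr^2(y'^2-y^2)\,e_1e_2,
\end{equation}
where $e_1$ and $e_2$ are averages of the values $h'(\nu\vr)$. Take $y'=1$ and $y=\sqrt{1-s^2}$.
Then $\xi=\sqrt{t-\sigma}$ extends as $\xi=\vr se$, where $e=\sqrt{e_1e_2}\neq0$ has argument
between $0$ and $\beta$. The function $e$ is analytic in $y\in[0,1]$, and $e_y=0$ at $y=0$. Its
leading singularity in $s$ is therefore $(1-s)^{3/2}$, and so $e\in W^{2,3/2}(0,1)$.

We claim that $\xi$ is uniformly close to $[0,\sqrt T]$ as $\delta\to0$. Since
$|1-\kappa\vr|\le2|1-\kappa y\vr|$, we have $\Re h(y\vr)\le\Re h(\vr)+\delta\log2$. Thus $\xi^2$
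lies within $O(\delta)$ of $[0,T]$. If $|\xi|$ is bounded below, so is $\Re h(\vr)$. Then
$\vr\to1$ and $|\arg\xi|\le\pi/2+o(1)$, which excludes the negative root. This proves the claim.
It gives (2), and the remaining statements except (1) follow from $k^0=e\,Z^0(\xi)/\xi$.

For (1), let $\xi,\xi'$ correspond to $s,s'\in[0,1]$ and the same $\vr$. By \eqref{fact},
$|\xi^2-\xi'^2|\ge c|\vr|^2|s^2-s'^2|$, and hence $|\xi-\xi'|\ge c|\vr||s-s'|$. Since $Z^0$ is
bi-Lipschitz on a fixed complex neighbourhood of $[0,\sqrt T]$, this treats two points on
the same half of the curve. For points on opposite halves, we need
\[
|Z^0(\xi)+Z^{0*}(\xi')|\ge c(|\xi|+|\xi'|).
\]
The arguments of $\xi$ and $\xi'$ differ by less than $\pi/2$, so
$|\xi+\xi'|\ge(|\xi|+|\xi'|)/\sqrt2$. By \eqref{Z0}, this gives the bound when $|\xi|+|\xi'|$ is
below a number independent of $\delta$. In the remaining range it follows, for small $\delta$,
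from $\Re Z^0>0$ and the claim. The case $\vr=0$ follows by continuity.
\end{proof}

\section{Solution of the problem with a fixed vortex line}

Let $k\in\K_r$ be given and close to $k^0$. We determine the circulation and the velocity in
three steps:
\begin{enumerate}
\item establish the calculus in the spaces of series;
\item solve the Kutta condition \eqref{K} for $\gamma$;
\item estimate the Cauchy integral in \eqref{N} without loss in $\vr$.
\end{enumerate}

{\bf Step 1. The spaces.} Put $\Lc=\ell^1(L^{3/2})$. Thus $\chi\in\A$ if and only if $\chi$,
$\chi_s$ and $sD\chi$ belong to $\Lc$. The velocity will lie in the space
\[
\A_1=\{c(\vr)+(1-s^2)\chi:\ c\in\Ss^1,\ \chi\in\A\},\qquad s\in(0,1),
\]
with norm $\|c\|_{\Ss^1}+\|\chi\|_\A$.

\begin{lemma}\label{spaces}
With constants independent of $n$,
\begin{gather}
\|\chi\|_{L^\infty}\le C(1+n)^{-1/6}\|\chi\|_n,\qquad
\|\chi\|_{L^1}\le C(1+n)^{-2/3}\|\chi\|_n,\label{trace}\\
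\|(1-s^2)^{j/2}\|_n\le Cn^{1/6}\qquad\text{for }j\in\{n-2,n\},\ j\ge1.\label{ext}
\end{gather}
The spaces $\Ss^1\subset\K\subset\A_1\subset\A$ are Banach algebras, and the inclusions are
continuous. Also, $k\mapsto s^2Dk$ is bounded from $\K$ to $\ell^1(L^\infty)$.
\end{lemma}

\begin{proof}
It suffices to work on $(0,1)$. Let $\lambda=(1+n)^{-1/2}$. For every $s$ there is an interval
in $[\lambda/2,1]$, of length $\lambda/2$, all of whose points are within $\lambda$ of $s$.
Comparing $\chi(s)$ with its mean over that interval gives
\[
|\chi(s)|\le\lambda^{1/3}\|\chi_s\|_{L^{3/2}}+C\lambda^{-5/3}\|s\chi\|_{L^{3/2}}
\le C\lambda^{1/3}\|\chi\|_n .
\]
Next,
$\|\chi\|_{L^1}\le\lambda\|\chi\|_{L^\infty}+\|s\chi\|_{L^{3/2}}\|1/s\|_{L^3(\lambda,1)}
\le C\lambda^{4/3}\|\chi\|_n$. This proves \eqref{trace}. Estimate \eqref{ext} follows from
$\int_0^1s^{3/2}(1-s^2)^b\,ds\le C(1+b)^{-5/4}$ for $b\ge-3/4$.

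The product rule and \eqref{trace} give $\|\chi\tilde\chi\|_{n+j}\le C\|\chi\|_n\|\tilde\chi\|_j$,
which implies the algebra properties. Let $k\in\K$. On $(1/2,1)$, both $Dk$ and $Dk_s$ are in
$\Lc$, so $k(\vr,1)\in\Ss^1$. On the same interval,
\[
\frac{k(\vr,1)-k(\vr,s)}{1-s}=\int_0^1k_s\big(\vr,1-\nu(1-s)\big)\,d\nu .
\]
By Minkowski's inequality this average is bounded on $L^{3/2}$ and on $W^{1,3/2}$. Hence
$k\in\A_1$. Finally, $\partial_s(s^2Dk)=2sDk+sD(sk_s)\in\Lc$.
\end{proof}

We will use the following consequence of the Cauchy estimates. Let $\Phi(\vr,x)$ be bounded and
holomorphic for $|\vr|<R$ and small $x\in X$, with values in a Banach space $X'$. Its $j$-linear
Taylor coefficient in $x$ has norm at most $C^{j+1}$ in $\ell^1(X')$, even with a polynomial
weight in $n$. Hence $x(\vr)\mapsto\Phi(\vr,x(\vr))$ is analytic from a ball of $\ell^1(X)$ to
$\ell^1(X')$. If $X=\mathbb C^d$ and $X'=W^{2,3/2}(0,1)$, the coefficients lie in $\K$, so small
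elements of $\K$ may be substituted for $x$, and the result is analytic in $\K$.

By Lemma \ref{base}, it follows that $1/k$, $G$ and $m$ are real analytic functions of $(\ve,k)$
near $(0,k^0)$, with values in $\K$. Also, $1/w_s^0$ belongs to $\A$, so $1/w_s\in\A$ is analytic
in $k$ by a Neumann series.

\begin{lemma}\label{tri}
Let $K$ be a bounded operator on a Banach space of series. Suppose that $K$ raises the order of
vanishing at $\vr=0$, and that for some $N$ it has norm at most $1/2$ on the series of order at
least $N$. Then $I-K$ is invertible.
\end{lemma}

\begin{proof}
We have $\|K^{N+j}\|\le2^{-j}\|K^N\|$, so the Neumann series converges.
\end{proof}

{\bf Step 2. The Kutta condition.} Let $\Ss^a_3$ be the space of real series in $\Ss^a$ of order at
least $3$. For $\gamma\in\Ss_3^{1/6}$, write
\begin{equation}\label{hat}
\phi=\frac{(1-s^2)\hat\gamma}{k},\qquad
\hat\gamma=\sum_{n\ge3}\gamma_n\vr^n(1-s^2)^{(n-2)/2}.
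\end{equation}
By \eqref{ext}, $\hat\gamma$ belongs to $\A$, and it vanishes at $s=\pm1$.

\begin{proposition}\label{prop-kutta}
For $k\in\K_r$ near $k^0$, the operator $\M_k:\Ss_3^{1/6}\to\Ss_3^{2/3}$ is an isomorphism, and it
depends analytically on $k$.
\end{proposition}

\begin{proof}
Boundedness and analyticity follow from \eqref{hat} and the second estimate in \eqref{trace}. The
symmetry of $k$ shows that $\M_k\gamma$ is real. It remains to invert $\M_{k^0}$.

For $s\ge0$, write $1/k^0=b(\vr)+\vr s\,b_1(\vr,s)$. By Lemma \ref{base}, $b$ is real, holomorphic and
zero free on $|\vr|\le R$, and $b_1$ is holomorphic there with values in $L^\infty$. Then
$\M_{k^0}=b\,\mathsf A+\mathsf R$, where
\[
\mathsf A\vr^n=a_n\vr^n,\qquad a_n=\frac1\pi\int(1-s^2)^{n/2}\asymp(1+n)^{-1/2}.
\]
Thus $b\,\mathsf A$ is an isomorphism. The operator $\mathsf R$ raises the order, and
\[
\|\mathsf R\vr^n\|_{\Ss^{2/3}}\le Cn^{2/3}\int_0^1s(1-s^2)^{n/2}ds
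\le Cn^{-1/2}\|\vr^n\|_{\Ss^{1/6}} .
\]
Apply Lemma \ref{tri} to $-(b\,\mathsf A)^{-1}\mathsf R$.
\end{proof}

By \eqref{fam}, the series $f_\ve(t)/\vr$ belongs to $\Ss^1_3$. From now on we take
\begin{equation}\label{gam}
\gamma=\gamma(\ve,k)=\M_k^{-1}\big(f_\ve(t)/\vr\big).
\end{equation}
For a general $\gamma$, the integral $\int\phi$ lies only in $\Ss^{2/3}$. For this choice it lies
in $\Ss^1$, and this gain is what the next step requires.

{\bf Step 3. The Cauchy integral.} Let $w\in W^{2,3/2}(-1,1)\subset C^{1,1/3}$ satisfy
$|w(s)-w(s')|\ge c|s-s'|$. Then $w_s\C_w$ differs from the finite Hilbert transform by an operator
with kernel $O(|s-s'|^{-2/3})$. Thus $\C_w$ is bounded on $L^{3/2}$, and it depends holomorphically
on $w$. By Step 1 and Lemma \ref{base}, $\C=\C_w$ is a bounded operator on $\Lc$ which depends
analytically on $k$. Directly from the definition,
\begin{equation}\label{comm}
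w\,\C\chi=\C[w\chi]+\int\chi .
\end{equation}

\begin{lemma}\label{cauchy}
Suppose that $\chi\in\A$ vanishes at $s=\pm1$ and that $\int\chi\in\Ss^1$. Then $\C\chi\in\A$.
It depends analytically on $k\in\K_r$ and on the pair $(\chi,\int\chi)\in\A\times\Ss^1$.
\end{lemma}

\begin{proof}
Put $H=\chi/w_s\in\A$. For $|\vr|<1$, an integration by parts gives
\[
\C\chi(s)=\int_{-1}^1H_s(s')\Big(\log|s-s'|+\log\frac{w(s)-w(s')}{s-s'}\Big)ds',
\]
with any continuous branch of the second logarithm. Differentiating in $s$ and in $\vr$, we find
\[
\partial_s\C\chi=w_s\,\C[H_s],\qquad
D\C\chi=\C[w_sDH]+Dw\,\C[H_s]-\C[H_sDw].
\]
The first formula shows that $\partial_s\C\chi\in\Lc$. Multiply the second by $w$ and use
\eqref{comm}. Since $\int(w_sDH-H_sDw)=D\int\chi$, we obtain
\[
k\,sD\C\chi=\C[kw_s\,sDH]+wDw\,\C[H_s]-\C[H_s\,wDw]+D\!\int\chi .
\]
Here $sDH$ and $H_s$ belong to $\Lc$, and $wDw=k\,s^2Dk$ belongs to $\ell^1(L^\infty)$ by Lemma
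\ref{spaces}. The last term is in $\Ss^0$ by hypothesis. Hence $sD\C\chi\in\Lc$. Each of these
formulas is a sum of products of analytic maps, which gives the analytic dependence.
\end{proof}

\begin{proposition}\label{prop-vel}
With $\gamma$ given by \eqref{gam}, the map $(\ve,k)\mapsto\C_w\phi$ is real analytic from a
neighbourhood of $(0,k^0)$ in $\mathbb R\times\K_r$ to $\A_1$. Its values have order at least $3$,
and they vanish for $\ve=0$. The series $(2\pi i)^{-1}\C_w\phi(\vr,0)$ is real.
\end{proposition}

\begin{proof}
Let $w_1=w(\vr,1)\in\Ss^1$ and $d=(w_1-w)/(1-s)$. Since $\K\subset\A_1$, we have $d\in\A$ on
$(-1,1)$. By Lemma \ref{base}(1) and a Neumann series, $1/d\in\A$ and $1/w_1\in\Ss^1$. By
\eqref{hat},
\[
\chi:=\frac{\phi}{w_1-w}=\frac{(1+s)\hat\gamma}{kd}
\]
belongs to $\A$ and vanishes at $s=\pm1$. Moreover, by \eqref{K},
\[
w_1\int\chi=\int\phi+\int sk\chi=\frac{\pi f_\ve}{\vr}+\int sk\chi .
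\]
The last integral is in $\Ss^1$, because $sD(k\chi)\in\Lc$. So Lemma \ref{cauchy} applies to $\chi$.
Now \eqref{comm} gives
\[
\C\phi=\int\chi+(1-s)\,d\,\C\chi\in\A_1 ,
\]
and every factor is analytic in $(\ve,k)$. The order and the vanishing at $\ve=0$ are inherited from
$\gamma$. Finally, $\phi(-s)=\phi^*(s)$ and $w(-s)=-w^*(s)$, so
$\C\phi(\vr,0)=-{\rm p.v.}\int\phi/w$ has purely imaginary coefficients.
\end{proof}

\section{Construction and properties of the vortex line}

Define the real Banach space
\[
\X=\{g\in\A_1:\ g(0,\cdot)=0,\ g(\vr,0)\text{ is real}\}.
\]
For $g\in\X$, let $Y$ be the series which solves
\begin{equation}\label{Y}
\Big(D+2+\frac{1-s^2}{s}\partial_s\Big)Y=g,\qquad Y(\vr,0)=0,
\end{equation}
and set $\J g=Y/s^2$. The next proposition recovers the derivative which is lost in passing from
the line to its velocity.

\begin{proposition}\label{prop-J}
The operator $\J:\X\to\K_r$ is bounded and does not lower the order. If $g$ has order at least $N$,
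then
\begin{equation}\label{tail}
\|Y\|_{\A_1}\le CN^{-1}\|g\|_{\A_1},\qquad \|s\J g\|_{\A_1}\le o(1)\|g\|_{\A_1}\quad(N\to\infty).
\end{equation}
\end{proposition}

\begin{proof}
Put $x=s^2$ and $r=-\log(1-x)$. It suffices to estimate a single term
$g=\vr^n(c+(1-x)\chi)$ with $n\ge1$, whose norm is $(1+n)|c|+\|\chi\|_n$. We omit the factor $\vr^n$.
Equation \eqref{Y} is $(n+2)Y+2(1-x)Y_x=g$. Hence
\begin{equation}\label{Yn}
\begin{aligned}
Y&=\frac c{n+2}+(1-x)\Big(\frac1nE\chi-\frac c{n+2}(1-x)^{n/2}\Big),\\
Y_x&=\frac c2(1-x)^{n/2}+\frac12\chi-\frac{n+2}{2n}E\chi ,
\end{aligned}
\end{equation}
where
\[
E\chi(r)=\frac n2\int_0^re^{-n(r-r')/2}\chi(r')\,dr' .
\]

We claim that $\|E\chi\|_n\le C\|\chi\|_n$, uniformly in $n\ge1$. In the variable $r$,
\[
\|s\chi\|_{L^{3/2}}^{3/2}=\frac12\int_0^\infty|\chi|^{3/2}s^{1/2}e^{-r}dr,\qquad
\|\chi_s\|_{L^{3/2}}^{3/2}=\sqrt2\int_0^\infty|\chi_r|^{3/2}s^{1/2}e^{r/2}dr .
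\]
Absorbing the exponential weights into the function changes the kernel of $E$ to
$\frac n2e^{-(n/2-b)r}$, with $b=-2/3$ or $b=1/3$. This kernel is decreasing and has integral at most
$3$. So the operator is dominated by a fixed multiple of the Hardy--Littlewood maximal function.
The maximal function is bounded on $L^{3/2}(\mu\,dr)$ for every Muckenhoupt weight $\mu\in A_{3/2}$
\cite{Mu}. The remaining weight $s^{1/2}\asymp\min(|r|,1)^{1/4}$ is of this type. Thus $E$ is uniformly
bounded in both weighted spaces. Furthermore,
\[
(E\chi)_r=E(\chi_r)-\chi(0)\,\partial_r(1-x)^{n/2}.
\]
By \eqref{trace} and \eqref{ext}, $|\chi(0)|\,\|(1-x)^{n/2}\|_n\le C\|\chi\|_n$. This proves the claim.

Now \eqref{Yn} and \eqref{ext} give the first estimate in \eqref{tail}, and also
$\|Y_x\|_\A\le C\|g\|_{\A_1}$. For $q=Y/s^2$ we have
\[
q(s)=2\int_0^1Y_x(\nu s)\,\nu\,d\nu,\qquad sq_s=2(Y_x-q),
\]
where $Y_x$ is regarded as a function of $s$. The dilation $\chi\mapsto\chi(\nu\,\cdot)$ has norm at
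most $\nu^{-5/3}$ for $\|\cdot\|_n$, and $\nu^{-2/3}$ is integrable. Hence $q\in\K$. The series
$q(\vr,0)=g(\vr,0)/2$ is real, so $q\in\K_r$.

Finally, for $0<\eta<1$ write
\[
s\J g=\frac{\eta s}{s+\eta}\,\J g+\frac1{s+\eta}\,Y .
\]
The function $\eta s/(s+\eta)$ has norm $O(\eta^{2/3})$ in the algebra $\A_1$. Therefore
$\|s\J g\|_{\A_1}\le(C\eta^{2/3}+C_\eta N^{-1})\|g\|_{\A_1}$, which gives the second estimate in
\eqref{tail}.
\end{proof}

For small $g\in\X$, define
\[
k[g]=k^0\sqrt{1+\J g/(k^0)^2}\in\K_r .
\]
Let $\N(\ve,k)$ be the expression \eqref{N}, with $\gamma$ given by \eqref{gam}, and set
\[
\T(\ve,g)=g-\N(\ve,k[g])+\N(0,k^0).
\]
Recall that $k^0$ solves \eqref{T} with right hand side $\N(0,k^0)$, and that the left hand side of
\eqref{T} is linear in $k^2$. Hence a zero of $\T$ gives a solution of the Reduced Problem.

We use the analytic implicit function theorem \cite[\S15]{De} in the following form. Let $\T$ be real
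analytic from a neighbourhood of $(0,0)$ in $\mathbb R\times\X$ to $\X$, with $\T(0,0)=0$ and
$D_g\T(0,0)$ bijective. Then $\T(\ve,g)=0$ has a real analytic branch of solutions $g(\ve)$ with
$g(0)=0$. The condition $\T(0,0)=0$ is clear.

{\bf Analyticity of $\T$.} By Step 1 of \S4 and Propositions \ref{prop-vel} and \ref{prop-J}, the map
$\T$ is real analytic with values in $\A_1$. By \eqref{fam}, the coefficient of $\vr^0$ in $\N(\ve,k)$
is always $\theta(0)$. At $s=0$ we have $m=1$, the term containing $G$ vanishes, and the other two terms
in \eqref{N} are real. Hence $\T$ takes values in $\X$.

{\bf Isomorphism of $D_g\T(0,0)$.} For $\ve=0$, the Cauchy integral vanishes for every $k$. Only the
term containing $G$ contributes to the derivative of $\N$. Thus $D_g\T(0,0)=I-K$, where
\[
Kg=\vr\big(c_1\,s\J g+c_2\,(s\J g)^*\big)
\]
for fixed $c_1,c_2\in\K$. This operator raises the order. By \eqref{tail}, its norm on the series of
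order at least $N$ tends to $0$. By Lemma \ref{tri}, $I-K$ is invertible.

We thus obtain a solution $(k,\gamma)$ of the Reduced Problem for all small $\ve$. It is analytic in
$\ve$, and
\begin{equation}\label{est}
\|k-k^0\|_\K+\|\gamma\|_{\Ss^{1/6}}\le C|\ve| .
\end{equation}
In case (a), we fix one small $\ve>0$ and undo the scaling. This gives $T=\ve^2$ and $h=\ve\vr$.

{\bf Return to the Euler equations.} We verify Definition \ref{def}. By Proposition \ref{prop-J} and
its proof, $Y_x$ and $DY$ are continuous. Hence \eqref{T} holds classically, and \eqref{BR} and
\eqref{kutta} follow. Also, $\Gamma'(t)=2\gamma/\theta$ is continuous and is $O(t^{3/2})$.

Fix $0<\vr\le1$. By \eqref{est} and Lemma \ref{base}, $w$ is a simple regular $C^{1,1/3}$ curve on
$[-1,1]$, and $w_s(0)=k(\vr,0)>0$. For $s>0$ we have $2\Re w(s)=w(s)-w(-s)\neq0$, so $Z$ lies in
$\mathbb H$. For small $\ve$ it avoids the pole of $F$. The tangent direction of $\Sigma_t$ is that of
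$F'(\vr w)w_s/s$. This function is nonzero, $C^{1/3}$ in $s$, and positive at $s=0$. Since the arclength
is comparable to $s^2$, we obtain (2).

By \eqref{split} and \eqref{K}, off the line,
\[
v=\frac{\bar\zeta}{\overline{F'(\zeta)}}
\Bigg(\frac{V-if}{\bar\zeta}+\overline{\frac1{\pi i}\int\frac{\phi}{\zeta/\vr-w}}\Bigg).
\]
The first two quotients are Lipschitz near the line. The density $\phi$ is H\"older continuous and
vanishes at both ends. By the Plemelj--Privalov theorem \cite{Mk}, the Cauchy integral is bounded and
H\"older continuous up to each side of the curve $w$, and the mean of its two limits is $\C\phi$. This
proves (3), with bounds uniform in $t$. It also shows that \eqref{BR} moves the line with the mean velocity.

For (4), we work in the laboratory frame; compare \cite{LNS}. Let $X(t,\sigma)$ be the position of the
line, and let $\langle u\rangle$ be the mean of the two limits of $u$ on it. The field $u$ is divergence
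free, and its curl is the measure $\omega=\int_0^t\delta_{X(t,\sigma)}\,d\Gamma(\sigma)$. We have
$X_t=\langle u\rangle$, and test functions supported in the fluid vanish at the edge. Hence
\[
\omega_t+\div(\langle u\rangle\omega)=0 .
\]
Off the line, $\div(u\otimes u)=\nabla|u|^2/2$. Let $\tau$ be the unit tangent and $\mathbf n=\tau^\perp$.
The normal component $u_{\mathbf n}$ is continuous across the line, $\omega$ has density $-[u_\tau]$, and
\[
\big[u\,u_{\mathbf n}-\tfrac12|u|^2\mathbf n\big]
=[u_\tau]\big(u_{\mathbf n}\tau-\langle u_\tau\rangle\mathbf n\big)=-[u_\tau]\,\langle u\rangle^\perp .
\]
Since $u$ is bounded, the free end contributes nothing. Thus
$\div(u\otimes u)=\nabla|u|^2/2+\langle u\rangle^\perp\omega$, and so $u_t+\div(u\otimes u)$ has zero curl
in the fluid. Its circulation along a large circle is $d\Gamma_0/dt=0$. It is therefore a gradient, which
proves (4).

{\bf Uniqueness.} Let $(k,\gamma)$ and $(\tilde k,\tilde\gamma)$ be two solutions in the class
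\eqref{class}. For small $|\vr|$, both curves $w$ are close in $W^{2,3/2}$ to the segment $h'(0)s$. So
\eqref{K} and \eqref{T} are identities between convergent power series, with $\N$ taking values in
$L^{3/2}$. On all real series, the operator $\M_k$ is triangular, with nonzero diagonal entries
$a_n/h'(0)$. Hence $\gamma$ and $\tilde\gamma$ are $O(\vr^3)$.

Suppose that $k-\tilde k=O(\vr^n)$, which is true for $n=1$. From
$\M_k(\gamma-\tilde\gamma)=(\M_{\tilde k}-\M_k)\tilde\gamma$ we get $\gamma-\tilde\gamma=O(\vr^{n+3})$.
By \eqref{N}, the two right hand sides of \eqref{T} then differ by $O(\vr^{n+1})$. The coefficient $y$ of
$\vr^n$ in $s^2(k^2-\tilde k^2)$ therefore satisfies
\[
(n+2)sy+(1-s^2)y_s=0,\qquad y(0)=0 .
\]
So $y=0$, and $k-\tilde k=O(\vr^{n+1})$. By induction, the two solutions coincide. The Main Theorem is
proved.

\begin{proof}[Proof of Theorem \ref{thm-lin}]
The analytic dependence was shown above. The estimate for $Z$ follows from \eqref{est}, \eqref{trace} and
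$\vr s\le C\sqrt{t-\sigma}$. Since $f_\ve=\ve f_1$, Proposition \ref{prop-kutta} and \eqref{est} give
\[
\gamma=\ve\,\M_{k^0}^{-1}(f_1/\vr)+O(\ve^2)\quad\text{in }\Ss^{1/6}.
\]
Let $\Gamma_1$ correspond under \eqref{ansatz} to $\gamma_1=\M_{k^0}^{-1}(f_1/\vr)$. In the original
variables, the equation $\M_{k^0}\gamma_1=f_1/\vr$ is \eqref{wagner}. The $C^1$ estimate follows from
$\Gamma'=2\gamma/\theta$.
\end{proof}

\end{document}
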